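\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assump}[theorem]{Assumptions}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\gr}{gr}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\s}{\mathfrak s}
\newcommand{\tor}{\mathfrak t}

\title{Simple locally linearly compact Lie algebras of finite growth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify the simple, compactly generated, complete $\Z$-filtered complex Lie algebras of finite growth in which open ideals of $L_0$ have finite codimension in their normalizers. No gradation is assumed, and the depth may be infinite. The infinite-dimensional ones are Cartan's four series, the loop algebras over $\C((t))$ and the Witt algebra $\C((t))\partial_t$. The main step, valid for Lie superalgebras of arbitrary growth, is the construction of a filtration whose associated graded algebra is semisimple.
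\end{abstract}

\maketitle

\section{Introduction}

Two classification theorems lie at the basis of the theory of infinite-dimensional Lie algebras. By the theorem of Cartan \cite{C}, in the form given by Guillemin \cite{G1,G2}, an infinite-dimensional simple linearly compact Lie algebra is one of the Lie algebras of formal vector fields
\begin{equation}\label{cartan}
W(n),\quad S(n),\quad H(2n),\quad K(2n+1).
\end{equation}
By the theorem of Mathieu \cite{M}, conjectured and proved in a special case by Kac \cite{K1}, an infinite-dimensional simple $\Z$-graded Lie algebra of finite growth is a polynomial version of \eqref{cartan}, a loop algebra, or the Witt algebra. The first theorem needs no gradation, but it only concerns algebras of finite depth, and so it misses the algebras of conformal field theory. The second one includes them, but takes a gradation as given.

The same division appears in the theory of Lie conformal superalgebras. Cantarini, Caselli and Kac \cite{CCK} attach Lie conformal superalgebras in $r$ indeterminates to linearly compact Lie superalgebras of vector fields, by inverting the $r$ even coordinates. For $r=1$ this localization gives algebras such as
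\begin{equation}\label{laurent}
\C((t))\partial_t,\qquad
\s((t))^\sigma=\{a(t)\in\s((t))\mid \sigma a(t)=a(e^{2\pi i/k}t)\},
\end{equation}
where $\s$ is a finite-dimensional simple Lie algebra and $\sigma$ is a diagram automorphism of order $k\leq 3$. The algebras \eqref{laurent} are \emph{locally} linearly compact, and this is the property on which normal ordering rests. For $r>1$ the localization loses it, and it is remarked in \cite{CCK} that the right notion of a vertex algebra is then unclear. One is led to ask which simple locally linearly compact Lie algebras exist at all.

In the present paper we answer this question for algebras of finite growth, under two finiteness conditions. Let $L=\bigcup_{n\in\Z}L_n$ be a simple complete filtered Lie algebra such that $\dim L_{-n}/L_n$ is bounded by a polynomial in $n$. Suppose that $L$ is generated by some $L_{-d}$, and that every open ideal of $L_0$ has finite codimension in its normalizer. Our main result (Theorem \ref{main}) is that \emph{$L$ is finite-dimensional or is one of the algebras \eqref{cartan}, \eqref{laurent}}. In particular, if $L$ is not linearly compact, then it depends on exactly one variable.

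Some condition on normalizers is needed, since otherwise all finitely generated simple Lie algebras of finite growth would occur, with the discrete topology. Both conditions hold if $L$ is linearly compact. They also hold if $L_0$ is an infinite-dimensional maximal subalgebra, so that we obtain an extension of Cartan's classification to such subalgebras of infinite codimension (Corollary \ref{primitive}).

The lack of a classification of simple filtered Lie algebras of finite growth is pointed out in \cite{LS}. The results in infinite depth known to us start from additional structure: a gradation \cite{K1,M}, a finite family of local fields \cite{DK}, or a Virasoro subalgebra \cite{CLY}. The obstacle is that $\gr L$ may carry no information. For instance, it is abelian for the filtration $L_n=t^{n+2}\C[[t]]\partial_t$ of the Witt algebra. In finite depth one passes to the Weisfeiler filtration \cite{W} attached to a maximal open subalgebra. In infinite depth this fails already for the Witt algebra, whose quotient by $\C[[t]]\partial_t$ has no non-zero finite-dimensional submodule.

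We therefore look for a good filtration by a variational method. We maximize a degree function on a set of real valuations of $L$, and show that the maximum is attained at a rational valuation. An abelian ideal of the associated graded algebra would allow us to increase the degree, so there is none (Theorem \ref{degeneration}). This step needs no growth condition and holds for Lie superalgebras. The modification along an ideal is modelled on Langton's semistable reduction \cite{La}, and the existence of a maximum uses generic limits, as in \cite{Bl}. The theorems of Cartan and Mathieu are used in the rest of the proof, and are not reproved.

The paper is organized in the following way. In Section \ref{sec:val} we introduce valuations and find one of maximal degree. In Section \ref{sec:deg} we construct the semisimple degeneration. Section \ref{sec:min} describes the minimal ideals of graded Lie algebras of finite growth. In Section \ref{sec:lift} we lift loop and Witt ideals from the degeneration to $L$. The classification is completed in Section \ref{sec:main}. The base field is $\C$.

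\section{Filtered Lie superalgebras and their valuations}\label{sec:val}

In Sections \ref{sec:val} and \ref{sec:deg} we allow Lie superalgebras. All subspaces are then $\Z/2\Z$-graded, and all the elements that we choose are even or odd.

\begin{definition}
A \emph{complete filtered} Lie superalgebra is a Lie superalgebra $L$ with a decreasing sequence of subspaces $L_n$, $n\in\Z$, such that
\[
[L_m,L_n]\subset L_{m+n},\qquad \dim L_n/L_{n+1}<\infty,\qquad L=\bigcup_nL_n=\varprojlim L/L_n .
\]
The $L_n$ are taken as a base of neighborhoods of $0$. A \emph{lattice} is a subspace lying between $L_n$ and $L_{-n}$ for some $n$. We say that $L$ is \emph{simple} if it is non-abelian and has no closed ideals except $0$ and $L$. We say that it has \emph{finite growth} if $\dim L_{-n}/L_n$ is bounded by a polynomial in $n$.
\end{definition}

\begin{assump}\label{ass}${}$
\begin{enumerate}
\item $L$ is simple.
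\item $L$ is generated by $U=L_{-d}$ for some $d\geq1$.
\item Every open ideal $K$ of $L_0$ has finite codimension in its normalizer $N(K)=\{y\in L\mid [y,K]\subset K\}$.
\end{enumerate}
\end{assump}

\begin{remark}
The filtration is not really an additional structure. Let $L$ be a simple topological Lie algebra which is not linearly compact, but is generated by an open linearly compact subspace $U$. Then
\[
L_{-1}=U,\qquad L_{-n-1}=L_{-n}+[U,L_{-n}],\qquad L_{n-1}=\{x\in L_{n-2}\mid [x,U]\subset L_{n-2}\}
\]
for $n\geq 1$ is a complete filtration which defines the topology of $L$.
\end{remark}

We use two compactness principles. The first is Chevalley's principle \cite{G1}: a decreasing sequence of lattices with zero intersection is a base of neighborhoods of $0$. The second is also well known.

\begin{lemma}\label{compact}
Let $X$ be an inverse limit of a sequence of finite-dimensional vector spaces. Let $Z_1\supset Z_2\supset\cdots$ be non-empty subsets of $X$, each the preimage of a constructible subset of one of these spaces. Then $\bigcap_kZ_k\neq\emptyset$.
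\end{lemma}
\begin{proof}
The space $X$ has countably many coordinates, and all $Z_k$ are defined over a countable subfield $F$ of $\C$. An ultraproduct of points $z_k\in Z_k$ is a point of every $Z_k$ with coordinates in an ultrapower of $\C$. These coordinates generate a countable extension of $F$, which embeds in $\C$ over $F$.
\end{proof}

Until the end of Section \ref{sec:deg}, $L$ is infinite-dimensional and satisfies Assumptions \ref{ass}. Then $0$ is not open, by (3), and hence $L_0\neq L$, by (1). For a subspace $Y$ we denote by $(\ad U)^kY$ the span of the elements $[u_1,[\dots[u_k,y]\dots]]$ with $u_i\in U$, $y\in Y$.

\begin{lemma}\label{uniform}
There is an integer $n_0\geq1$ such that
\begin{equation}\label{generation}
U\subset L_0+\sum_{k=0}^{n_0}(\ad U)^kY
\end{equation}
for $Y=L_1$, and for $Y=\C y$ whenever $y\in N(L_1)\setminus L_1$.
\end{lemma}
\begin{proof}
If $Y\neq0$, then $\sum_{k\geq0}(\ad U)^kY$ is a non-zero ideal, hence is dense. As $\dim U/L_0<\infty$, \eqref{generation} holds for some $n_0$ depending on $Y$. Let $Z_n$ be the set of $y\in N(L_1)\setminus L_1$ for which it fails with $n_0=n$. This is the preimage of a constructible subset of the finite-dimensional space $N(L_1)/L_{nd+1}$. The sets $Z_n$ decrease and have empty intersection, so one of them is empty by Lemma \ref{compact}.
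\end{proof}

We fix the constants
\[
\eta=1/n_0,\qquad r_0=n_0d,\qquad R=r_0+2d.
\]

\begin{definition}
A \emph{valuation} of $L$ is a function $v:L\to\R\cup\{\infty\}$ such that the sets $V_r=\{x\mid v(x)\geq r\}$, $r\in\R$, are subspaces and $[V_a,V_b]\subset V_{a+b}$. We let $\mathcal V$ be the set of valuations such that
\[
L_n\subset V_n\ \text{ for all integers }n\in[-d,R],\qquad U\not\subset V_0 .
\]
The \emph{degree} of $v\in\mathcal V$ is
\[
\deg v=\int_{-d}^R\dim\big((V_r\cap U)/L_R\big)\,dr .
\]
\end{definition}

The given filtration defines an element $v_0$ of $\mathcal V$, namely $v_0(x)=\sup\{n\mid x\in L_n\}$. The degree is bounded on $\mathcal V$, and we denote its supremum by $\mu$.

\begin{lemma}\label{bounds}
Let $v\in\mathcal V$. Then:
\begin{itemize}
\item[(a)] $U\not\subset V_{-\eta}$;
\item[(b)] $V_{r_0}\subset L_1$;
\item[(c)] if $t\geq0$ and $V_{r_0+2t}$ is open, then $V_{-t}$ is a lattice. In particular $V_{-d}$ is a lattice.
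\end{itemize}
\end{lemma}
\begin{proof}
(a) If $U\subset V_{-\eta}$, then $(\ad U)^kL_1\subset V_{1-k\eta}\subset V_0$ for $k\leq n_0$. By \eqref{generation} we get $U\subset V_0$, a contradiction.

(b) Otherwise choose $y\in V_{r_0}\setminus L_1$ with $v_0(y)$ maximal. The elements of $[L_1,y]$ lie in $V_{r_0}$ and have larger $v_0$, so they lie in $L_1$. Thus $y\in N(L_1)\setminus L_1$. Since $(\ad U)^ky\subset V_{r_0-kd}\subset V_0$ for $k\leq n_0$, we again get $U\subset V_0$.

(c) By (b), $K=V_{r_0+t}$ is an open ideal of $L_0$. The bracket defines a linear map from $V_{-t}$ to the finite-dimensional space $\operatorname{Hom}(K/V_{r_0+2t},V_{r_0}/K)$. Its kernel lies in $N(K)$. Hence $\dim V_{-t}/K<\infty$.
\end{proof}

\begin{proposition}\label{maximum}
There exists $v\in\mathcal V$ with $\deg v=\mu$.
\end{proposition}
\begin{proof}
Write $U=X\oplus L_R$ and let $m=\dim X$. Take $v_j\in\mathcal V$, $j\geq1$, with $\deg v_j\to\mu$. Choose a basis $x^j=(x^j_1,\dots,x^j_m)$ of $X$ adapted to the flag cut out on $X$ by $v_j$, and set $w^j_i=\min(v_j(x^j_i),R)\in[-d,R]$. Then $\deg v_j=\sum_i(w_i^j+d)$. Passing to a subsequence, we may assume that $w_i^j\to w_i$ and that the parity of $x^j_i$ does not depend on $j$. So $\sum_i(w_i+d)=\mu$.

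Let $x=(x_1,\dots,x_m)$ be a basis of $X$ with these parities. Consider Lie monomials whose entries are the $x_i$, with weight $w_i$, and elements of $L_R$, with weight $R$. Let $B_k(x)$ be the span of those having at most $k$ entries and total weight $>-\eta$. Let $Z_k$ be the set of bases $x$ such that
\begin{equation}\label{Zk}
L_n\subset L_R+\langle x_i\mid w_i\geq n\rangle\ \text{ for all integers }n\in[-d,R],\qquad U\not\subset B_k(x).
\end{equation}
The first condition gives $L_0\subset B_k(x)\subset L_{-kd}$. Modulo $L_0$, the space $B_k(x)$ is spanned by finitely many vectors depending polynomially on $x$. Hence $Z_k$ is constructible.

For fixed $k$ and large $j$ we have $x^j\in Z_k$. Indeed, for large $j$ the inequality $w_i^j\geq n$ implies $w_i\geq n$, which gives the first condition. Also, $v_j>-\eta$ on $B_k(x^j)$ for large $j$, so the second condition follows from Lemma \ref{bounds}(a). By Lemma \ref{compact} there is a basis $x\in\bigcap_kZ_k$.

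For $y\in L$ let $v(y)$ be the supremum of the $r$ such that $y$ is a linear combination of monomials of total weight $\geq r$. This is a valuation, because $U$ generates $L$. By \eqref{Zk}, $L_n\subset V_n$ for $-d\leq n\leq R$. If $U\subset V_0$, then $X$, and hence $U$, would lie in some $B_k(x)$. So $v\in\mathcal V$. Since $v(x_i)\geq w_i$, we have $\deg v\geq\mu$.
\end{proof}

\section{The semisimple degeneration}\label{sec:deg}

The valuation of Proposition \ref{maximum} need not be discrete or continuous. We keep a finite part of it and rebuild the rest.

\begin{definition}
Let $\eps$ be the inverse of a positive integer. A \emph{truncated filtration} of step $\eps$ is a decreasing family $A$ of lattices $A_r$, $r\in\eps\Z\cap[-d,R]$, such that $L_n\subset A_n$ for integral $n$, $U\not\subset A_0$, and
\begin{equation}\label{window}
[A_a,A_b]\subset A_{a+b}\quad\text{whenever }a+b\in[-d,R].
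\end{equation}
Its degree is $\deg A=\eps\sum_{r>-d}\dim\big((A_r\cap U)/L_R\big)$.
\end{definition}

Given $A$, we define subspaces $P_r$, $r\in\eps\Z$, in the manner of Weisfeiler \cite{W}:
\begin{equation}\label{weis}
P_r=\begin{cases}
P_{r+\eps}+\sum_{a,b<0,\ a+b=r}[P_a,P_b]&\text{if }r<-d,\\
A_r&\text{if }-d\leq r\leq0,\\
\{x\in P_{r-\eps}\mid [A_a,x]\subset P_{r+a}\text{ for }-d\leq a<0\}&\text{if }r>0.
\end{cases}
\end{equation}

\begin{lemma}\label{extension}
We have $[P_a,P_b]\subset P_{a+b}$ for all $a,b$, and $A_r\subset P_r$ for $-d\leq r\leq R$. There is an integer $c\geq1$ such that $L_{ck}\subset P_{k\eps}$ for all $k\geq0$. In particular the $P_r$ define a valuation in $\mathcal V$ of degree $\geq\deg A$, and so $\deg A\leq\mu$.
\end{lemma}
\begin{proof}
If $-d\leq a<0$, the first inclusion holds for every $b$ by \eqref{window} and \eqref{weis}. It follows for all $a<0$ by descending induction on $a$ and the Jacobi identity. For $a,b\geq0$ we use induction on $a+b$, the case $a=b=0$ being \eqref{window}. If $a+b>0$, then $[P_a,P_b]\subset P_{a+b-\eps}$, and for $-d\leq e<0$ we have
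\[
[A_e,[P_a,P_b]]\subset[P_{a+e},P_b]+[P_a,P_{b+e}]\subset P_{a+b+e},
\]
as required. The inclusion $A_r\subset P_r$ follows from \eqref{window} by induction on $r$.

Choose $c\geq1$ with $A_{-d}\subset L_{-c}$. We have $L_0\subset P_0$. If $L_{ck}\subset P_{k\eps}$, then $[A_a,L_{c(k+1)}]\subset P_{k\eps}\subset P_{(k+1)\eps+a}$ for $a<0$, whence $L_{c(k+1)}\subset P_{(k+1)\eps}$. Finally, $\bigcup_rP_r=L$ because $U\subset P_{-d}$, and $U\not\subset P_0=A_0$.
\end{proof}

\begin{lemma}\label{rational}
There exists a truncated filtration of degree $\mu$.
\end{lemma}
\begin{proof}
Let $v\in\mathcal V$ have degree $\mu$. Since $V_{-d}$ is a lattice, the function $w=\min(v,R)$ takes a finite set $\Sigma$ of values on it. Let $\Gamma$ be the $\Q$-span of $\Sigma\cup\{1\}$. It contains $\mu$. Among the $\Q$-linear maps $\phi:\Gamma\to\R$ with $\phi(1)=1$, those with values in $\Q$ are dense. Choose one of the latter so close to the inclusion that it preserves the order on the finite set
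\[
\Sigma\cup(\Sigma+\Sigma)\cup(\Z\cap[-d,R]).
\]
We may also require $\phi(\mu)\geq\mu$. This is automatic if $\mu\in\Q$, and otherwise $\phi(\mu)$ is a non-constant affine function of $\phi$.

Choose $\eps$ with $\phi(\Sigma)\subset\eps\Z$, and let $A_r=\{x\in V_{-d}\mid\phi(w(x))\geq r\}$. Then $L_n\subset A_n$ and $U\not\subset A_0$. If $x\in A_a$, $y\in A_b$ and $a+b\in[-d,R]$, then $w(x)+w(y)\geq-d$. So $[x,y]\in V_{-d}$ and $w([x,y])\geq\min(w(x)+w(y),R)$. Applying $\phi$ we obtain \eqref{window}. Computing in an adapted basis gives $\deg A=\phi(\mu)\geq\mu$, and equality holds by Lemma \ref{extension}.
\end{proof}

For a $\Z$-graded space $G$ we write $G_{\geq n}=\bigoplus_{j\geq n}G_j$, and similarly $G_{\leq n}$. The spaces $G_{\geq n}$ are called the \emph{tails} of $G$. If $x$ lies in the $n$-th member of a filtration, its class in degree $n$ of the associated graded space is called its \emph{symbol}. The next result is the key to the classification.

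\begin{theorem}\label{degeneration}
Let $L$ be an infinite-dimensional complete filtered Lie superalgebra satisfying Assumptions \ref{ass}. Then $L$ has a complete filtration $(F_n)_{n\in\Z}$ defining the same topology, for which there are integers $c,d_1\geq1$ and a finite-dimensional graded subspace $\Omega\subset G_{\geq0}$ of $G=\bigoplus_nF_n/F_{n+1}$ with the following properties.
\begin{itemize}
\item[(a)] $L_{cn}\subset F_n$ for all $n\geq0$.
\item[(b)] No non-zero homogeneous element of $G$ commutes with a tail of $G$.
\item[(c)] Let $H$ be a graded subalgebra of $G$ containing $G_{\geq-d_1}$. Then every non-zero graded ideal of $H$ is unbounded above, has non-zero intersection with $\Omega$, and is non-abelian.
\end{itemize}
\end{theorem}
\begin{proof}
Let $A$ be a truncated filtration of degree $\mu$ and step $\eps$, and let $P_r$ be given by \eqref{weis}. We index $F$ and $G$ by $\eps\Z$, and divide all indices by $\eps$ at the end, so that $d_1=d/\eps$. Set
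\[
F_t=\{y\in L\mid [y,P_r]\subset P_{r+t}\text{ for all sufficiently large }r\}.
\]
Then $P_t\subset F_t$ and $[F_a,F_b]\subset F_{a+b}$. Suppose that $U\subset F_0$. Since $L_0$ preserves every $P_r$ and $\dim U/L_0<\infty$, the proper open subspace $P_r$ would be an ideal for large $r$, which is impossible. So $F$ defines a valuation in $\mathcal V$. By Lemma \ref{bounds}(c) all $F_t$ are lattices. Their intersection is a proper closed ideal, hence zero, and by Chevalley's principle they define the topology of $L$. Property (a) follows from Lemma \ref{extension}.

We claim that
\begin{equation}\label{equal}
F_r=P_r\quad\text{for all }r\geq r_0 .
\end{equation}
Both $P$ and $F$ have degree $\mu$, so $F_r\cap U=P_r\cap U$ for $-d<r\leq R$. As $F_{r_0}\subset U$ by Lemma \ref{bounds}(b), this proves \eqref{equal} for $r\leq R$. If $r>R$ and $x\in F_r$, then by induction $x\in P_{r-\eps}$ and $[A_a,x]\subset F_{r+a}=P_{r+a}$ for $-d\leq a<0$. Hence $x\in P_r$.

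If the symbol of $y\in F_t$ commutes with a tail of $G$, then \eqref{equal} gives $[y,P_r]\subset P_{r+t+\eps}$ for large $r$. So $y\in F_{t+\eps}$, which proves (b).

Let $H\supset G_{\geq-d}$ be a graded subalgebra and $I$ a non-zero graded ideal of $H$. If $I$ were bounded above, each of its elements would commute with a tail of $G$, contrary to (b). Next, let $r\geq R$ and suppose that the symbol of $x\in F_r$ commutes with $G_a$ for $-d\leq a<0$. By \eqref{equal} we have $[A_a,x]\subset P_{r+a+\eps}$ for these $a$, so $x\in P_{r+\eps}$ and the symbol is zero. Starting from an element of $I$ of large degree and lowering the degree by steps of at most $d$, we see that $I$ meets
\[
\Omega=\bigoplus_{R-d\leq r<R}G_r .
\]

Suppose finally that $I$ is abelian. Let $\tilde I_r$ be the preimage of $I_r$ in $F_r$. For $a,b\geq-d$ we have
\[
[F_a,\tilde I_b]\subset\tilde I_{a+b},\qquad[\tilde I_a,\tilde I_b]\subset F_{a+b+\eps}.
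\]
Therefore
\[
A'_r=F_r,\qquad A'_{r+\eps/2}=\tilde I_r\qquad(r\in\eps\Z),
\]
with indices restricted to $[-d,R]$, is a truncated filtration of step $\eps/2$. For some $r\in[R-d,R)$ we have $F_{r+\eps}\subsetneq\tilde I_r\subset U$. Hence $\deg A'>\mu$, contradicting Lemma \ref{extension}.
\end{proof}

\section{Minimal ideals of graded Lie algebras}\label{sec:min}

From now on we consider Lie algebras only. Graded Lie algebras are $\Z$-graded with finite-dimensional components, and their ideals are understood to be graded. Such an algebra $S$ has finite growth if $\dim S_n$ is bounded by a polynomial in $|n|$. It is \emph{graded simple} if it is non-abelian and has no ideals except $0$ and $S$. We use Mathieu's theorem in the following form. For the gradations and the description of loop algebras see also \cite{K1} and \cite[Chapters 7--9]{K2}.

\begin{theorem}[\cite{M}]\label{mathieu}
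A graded simple Lie algebra $S$ of finite growth is one of the following.
\begin{enumerate}
\item A finite-dimensional simple Lie algebra, or a simple Lie algebra of polynomial vector fields of Cartan type. In these cases $S$ is finitely generated, its adjoint module is irreducible with only scalar endomorphisms, and its gradation is bounded on at least one side.
\item The Witt algebra, with basis $e_i$, $i\in\Z$, bracket $[e_i,e_j]=(j-i)e_{i+j}$, and $\deg e_i=i\rho$ for some $\rho>0$.
\item A loop algebra, that is, a derived affine Kac--Moody algebra modulo its center, with homogeneous Chevalley generators. It is a Lie algebra of finite rank over $\C[t,t^{-1}]$, where $t$ is homogeneous of degree $\rho>0$.
\end{enumerate}
\end{theorem}

The two results below are graded analogues of theorems of Block \cite{B} and Guillemin \cite{G1} on minimal ideals. We prove them because no chain condition is available here. We set $\gamma_1Q=Q$ and $\gamma_{k+1}Q=[Q,\gamma_kQ]$. If $Q$ is an ideal of $I$, then a Lie monomial in elements of $I$ with at least $k$ entries in $Q$ lies in $\gamma_kQ$.

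\begin{lemma}\label{maxideal}
Let $I$ be a non-abelian minimal ideal of a graded Lie algebra $H$. Then $I$ has an ideal $J$ such that $I/J$ is graded simple.
\end{lemma}
\begin{proof}
By minimality, $I$ is perfect and has zero center. Let $Q$ be a proper ideal of $I$. The Leibniz rule gives $[H,\gamma_{k+1}Q]\subset\gamma_kQ$. So $\bigcap_k\gamma_kQ$ is an ideal of $H$, and therefore is zero.

Let $x\in I$ be homogeneous and non-zero. Since $[I,x]$ generates $I$ as an $H$-module, there is a finite relation
\[
x=\sum_iu_i[z_i,x].
\]
Here the $z_i\in I$ are homogeneous, and the $u_i$ are words of length $\leq\ell$, for some $\ell\geq1$, in the operators $\ad y$, where $y$ runs over a finite set of homogeneous elements of $H$. Let $Q$ be the ideal of $I$ generated by the finitely many elements $wz_i$, where $w$ is a word of length $\leq2\ell$ in the same operators.

Substituting the relation into itself and using the Leibniz rule, we write $x$, for every $k$, as a sum of terms
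\[
[w_1z_{i_1},[\dots[w_{2k}z_{i_{2k}},w_0x]\dots]],
\]
where the words $w_j$ have total length $\leq2k\ell$. At least $k$ of $w_1,\dots,w_{2k}$ have length $\leq2\ell$. Hence $x\in\gamma_kQ$ for all $k$, and so $Q=I$. Thus $I$ is finitely generated as an ideal of itself, and has a maximal ideal $J$. The quotient is non-abelian because $I$ is perfect.
\end{proof}

\begin{proposition}\label{minimal}
Let $I$ be a non-abelian minimal ideal of a graded Lie algebra $H$. Suppose that $I$ has finite growth and is unbounded above. Then either $I$ is a loop algebra or the Witt algebra, or $[H_{\leq-n},I]=0$ for some $n$.
\end{proposition}
\begin{proof}
Let $S=I/J$ be as in Lemma \ref{maxideal}. Let $H'=\{y\in H\mid[y,J]\subset J\}$, a graded subalgebra of $H$. For $y\in H$ the map
\[
\theta_y:J\to S,\qquad z\mapsto[y,z]+J,
\]
is a homomorphism of $I$-modules, and it vanishes exactly when $y\in H'$.

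Let $y_1,\dots,y_m$ be homogeneous of degrees $g_1,\dots,g_m$, and suppose that $(\theta_{y_1},\dots,\theta_{y_m}):J\to S^m$ is onto. We claim that
\begin{equation}\label{count}
\dim I_r\geq\sum_{a\in\Z_{\geq0}^m}\dim S_{r+a_1g_1+\dots+a_mg_m}.
\end{equation}
Write $y^a=(\ad y_1)^{a_1}\cdots(\ad y_m)^{a_m}$ and let $|a|=k\geq1$. By the Leibniz rule $y^a$ maps $\gamma_{k+1}J$ into $J$. Choose indices $i_1,\dots,i_k$ in which $i$ occurs $a_i$ times. Given $s_1,\dots,s_k\in S$, choose $z_j\in J$ with $\theta_{y_i}(z_j)=\delta_{i,i_j}s_j$. For $|b|=k$ we get
\[
y^b[z_1,[\dots,z_k]\dots]+J=\delta_{a,b}\,a_1!\cdots a_m!\,[s_1,[\dots,s_k]\dots],
\]
since only the terms in which each $z_j$ is differentiated once survive. As $S$ is perfect, the $y^a$ with $|a|=k$ define a surjection of $\gamma_kJ/\gamma_{k+1}J$ onto $\bigoplus_{|a|=k}S$. Adding these over $k$, together with $I/J=S$, gives \eqref{count}.

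We now apply Theorem \ref{mathieu} to $S$. Suppose that $S$ is a loop algebra or the Witt algebra. If a homogeneous $y$ of degree $g$ lies outside $H'$, then $\theta_y$ is onto, and \eqref{count} gives $\dim I_0\geq\sum_{k\geq0}\dim S_{kg}$. This sum is infinite, because $S_j\neq0$ whenever $\rho$ divides $j$. Hence $H'=H$, so that $J=0$ and $I=S$.

Suppose that $S$ is as in case (1). Then $(\theta_{y_1},\dots,\theta_{y_m})$ is onto whenever the $y_i$ are linearly independent modulo $H'$, since a proper submodule of $S^m$ is killed by a non-trivial linear combination of the projections. The sums \eqref{count} are finite, so the degrees occurring in $H/H'$ are non-zero and all of the same sign. Since $I$ has finite growth, \eqref{count} also bounds $m$. Thus $\dim H/H'<\infty$.

Assume that $H/H'$ has a positive degree. Then $S$ is bounded above, by \eqref{count}, and $H_{\leq0}\subset H'$. For $x\in I$ of large degree we get
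\[
\mathcal U(H)x=\mathcal U(H_{\leq0})\,\mathcal U(H_{\geq1})x\subset J,
\]
so $x=0$ by the minimality of $I$. This contradicts our hypothesis. Hence $H_{\geq0}\subset H'$. Moreover $S$ is bounded below. This follows from \eqref{count} if $H'\neq H$, and from the fact that $S=I$ is unbounded above if $H'=H$.

For large $n$ we therefore have $H_{\leq-n}\subset H'$, and $H_{\leq-n}$ kills a finite set of generators of $S$ for reasons of degree. So $M=[H_{\leq-n},I]$ lies in $J$. It is stable under $H_{\leq-1}$, so the ideal of $H$ that it generates is $\mathcal U(H_{\geq0})M\subset J$. Hence $M=0$.
\end{proof}

\section{Loop algebras and the Witt algebra}\label{sec:lift}

In this section $S$ is a loop algebra or the Witt algebra, graded as in Theorem \ref{mathieu}. No non-zero element of $S$ commutes with a tail of $S$. Also, $[S_{\geq n},S_{\geq n}]$ contains a tail for every $n\geq0$. For the Witt algebra this is clear. For a loop algebra it holds because $S$ is perfect, so that $S_{\geq n}/[S_{\geq n},S_{\geq n}]$ is a finitely generated torsion $\C[t]$-module.

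\begin{lemma}\label{tails}
Every homogeneous derivation $\delta:S_{\geq n}\to S$, $n\geq0$, agrees on some tail with a derivation of $S$.
\end{lemma}
\begin{proof}
For the Witt algebra write $\delta e_i=c_ie_{i+m}$ for large $i$. Then
\[
(j-i)c_{i+j}=(j-i-m)c_i+(j-i+m)c_j ,
\]
and $\ad e_m$ corresponds to $c_i=i-m$. For a large $p>|m|$ set $a_p=c_p/(p-m)$ and $b_j=c_j-a_p(j-m)$. As $b_p=0$, we have $(j-p)b_{j+p}=(j-p+m)b_j$. It follows that $b_j=O(j^{m/p})=o(j)$. So $a_p=\lim_jc_j/j$ does not depend on $p$, and $\delta$ is a multiple of $\ad e_m$ on a tail.

For a loop algebra let $\psi=\delta t-t\delta$. Then $\psi[x,y]=[\psi x,y]$ for $x,y\in S_{\geq n}$, and so $\psi(t[x,y])=[\psi x,ty]=t\psi[x,y]$. Thus $\psi$ commutes with $t$ on a tail. Inverting $t$, we extend it from this tail to an element of the centroid of $S$. Let $D$ be the derivation acting by $j/\rho$ on $S_j$. Then $\delta-\psi t^{-1}D$ commutes with $t$ on a tail, so it extends in the same way to a derivation of $S$.
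\end{proof}

For the rest of the section let $L$, $F$, $G$ and $d_1$ be as in Theorem \ref{degeneration}. Symbols refer to the filtration $F$.

\begin{proposition}\label{ideal}
If $S$ is an ideal of a graded subalgebra $H\supset G_{\geq-d_1}$, then it is an ideal of $G$.
\end{proposition}
\begin{proof}
We first show that a homogeneous $z\in G$ which commutes with a tail of $S$ commutes with $S$. Let $a\in S$ be homogeneous and let $x\in G$ have large degree. Then $[z,x]$ lies in $H$ and commutes with a tail of $S$. A derivation of $S$ which kills a tail is zero, since each of its values commutes with a tail. So $[a,[z,x]]=0$. Also $[z,[a,x]]=0$, because $[a,x]\in S$ has large degree. Hence $[a,z]$ commutes with a tail of $G$, and is zero by Theorem \ref{degeneration}(b).

Now let $y\in G$ be homogeneous. For large $n$ we have $[y,S_{\geq n}]\subset H$, and so $[y,[S_{\geq n},S_{\geq n}]]\subset S$. By Lemma \ref{tails}, $\ad y$ agrees on a tail of $S$ with a homogeneous derivation $\delta$ of $S$. For homogeneous $a\in S$, the element $[y,a]-\delta a$ commutes with a tail of $S$, hence with $S$. Therefore $[y,[a,b]]=\delta[a,b]\in S$ for all $a,b\in S$. It remains to recall that $S$ is perfect.
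\end{proof}

We shall lift $S$ to $L$ by means of weight spaces. Let $\mathfrak a\subset F_0$ be a finite-dimensional abelian subalgebra. For $\beta\in\mathfrak a^*$ let $L^\beta$ be the space of $x\in L$ such that $(\ad a-\beta(a))^kx\to0$ for all $a\in\mathfrak a$. Decomposing the finite-dimensional $\mathfrak a$-modules $F_m/F_n$ and passing to the limit, we obtain the following facts:
\begin{itemize}
\item[-] the $L^\beta$ are closed, and $[L^\beta,L^{\beta'}]\subset L^{\beta+\beta'}$;
\item[-] $\gr L^\beta$ is the generalized weight space $G^\beta$ for the action of the symbols of $\mathfrak a$;
\item[-] the sum of the $L^\beta$ is dense, and equals $L$ if there are finitely many weights.
\end{itemize}
The closed subalgebra generated by the $L^\beta$ with $\beta\neq0$ is normalized by all weight spaces, hence is an ideal. So, if there is a non-zero weight,
\begin{equation}\label{generate}
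\text{the spaces $L^\beta$, $\beta\neq0$, generate a dense subalgebra of $L$.}
\end{equation}

\begin{proposition}\label{witt}
If the Witt algebra $S$ is an ideal of $G$, then $L\cong\C((t))\partial_t$.
\end{proposition}
\begin{proof}
Let $h\in F_0$ have symbol $e_0$, and take $\mathfrak a=\C h$. Since $S$ acts trivially on $G/S$, the weights are integers. For $k\neq0$ the space $L^k$ is spanned by one element $\tilde e_k$, with symbol $e_k$. Comparing symbols, we find $[\tilde e_i,\tilde e_j]=(j-i)\tilde e_{i+j}$ for $i,j,i+j\neq0$.

An element $x\in L^0$ acts on $\tilde e_k$ by a scalar $\chi_k$. We have $\chi_{i+j}=\chi_i+\chi_j$ for $i\neq j$ and $i,j,i+j\neq0$, whence $\chi_k=k\chi_1$. By \eqref{generate}, $x-\chi_1h$ is central, and so it is zero. Thus $L^0=\C h$, and comparing symbols once more gives $[\tilde e_{-k},\tilde e_k]=2kh$. It follows that $G=S$ and that $L$ is the completion of $S$.
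\end{proof}

\begin{proposition}\label{loop}
If a loop algebra $S$ is an ideal of $G$, then $L\cong\s((t))^\sigma$ for some $\s$ and $\sigma$.
\end{proposition}
\begin{proof}
Let $e_i,f_i,h_i$, $0\leq i\leq\ell$, be homogeneous Chevalley generators of $S$, with Cartan matrix $(a_{ij})$. Let $\tor\subset S_0$ be the span of the $h_i$, and $\alpha_i\in\tor^*$ the weight of $e_i$. The non-zero weights of $\tor$ in $S$, and hence in $G$, form a finite, possibly non-reduced, root system $\Delta$. Each root has the length of some $\alpha_i$, so we may number the nodes so that $\alpha_0$ has maximal length in $\Delta$. The $e_i,f_i$ with $i\geq1$ generate a finite-dimensional semisimple graded subalgebra $\mathfrak k$ with Cartan subalgebra $\tor$.

We first lift $\mathfrak k$, as in the proof of Levi's theorem. Choose a linear map $\varphi:\mathfrak k\to L$ which sends each $x\in\mathfrak k_r$ to an element of $F_r$ with symbol $x$. Suppose that, for some $k\geq1$,
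\[
[\varphi x,\varphi y]-\varphi[x,y]\in F_{r+r'+k}\qquad\text{for all }x\in\mathfrak k_r,\ y\in\mathfrak k_{r'}.
\]
This holds for $k=1$. The symbol of the left-hand side is a $2$-cocycle of degree $k$ on $\mathfrak k$ with values in $G$. The $\mathfrak k$-module $G$ is locally finite, because $S$ is locally finite and $G/S$ is trivial. So $H^2(\mathfrak k,G)=0$, and a correction of $\varphi$ of degree $k$ replaces $k$ by $k+1$. In the limit $\varphi$ becomes a homomorphism. Taking $\mathfrak a=\varphi(\tor)$ we get $L=\bigoplus_{\beta\in\Delta\cup\{0\}}L^\beta$.

We shall use the following observation. Let $(e,h,f)$ be an $\mathfrak{sl}_2$-triple in $L$, with $e\in L^\alpha$ for some $\alpha\neq0$, and with $h\in L^0\cap F_0$ of symbol $\bar h\in\tor$. Then
\begin{equation}\label{scalar}
\ad h\text{ acts on each }L^\beta\text{ by the scalar }\beta(\bar h).
\end{equation}
Indeed, $\ad e$ is nilpotent since $\Delta$ is finite, and this forces $\ad h$ to be diagonalizable. It preserves $L^\beta$, and taking the symbol of an eigenvector shows that $\beta(\bar h)$ is its only eigenvalue there.

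Put $\tilde e_i=\varphi(e_i)$ and $\tilde f_i=\varphi(f_i)$ for $i\geq1$, and $\tilde h_i=\varphi(h_i)$ for $i\geq0$. By \eqref{scalar}, $\varphi(\tor)$ acts on $L^\beta$ by the character $\beta$. Choose $\tilde e_0\in L^{\alpha_0}$ with symbol $e_0$. Since $\alpha_0$ has maximal length, $G^{\pm\alpha_0}$ are the eigenspaces of $\ad h_0$ in $S$ for the eigenvalues $\pm2$. So $(\ad e_0)^2:G^{-\alpha_0}\to G^{\alpha_0}$ is bijective. By completeness, so is $(\ad\tilde e_0)^2:L^{-\alpha_0}\to L^{\alpha_0}$. Define $\tilde f_0\in L^{-\alpha_0}$ by $(\ad\tilde e_0)^2\tilde f_0=-2\tilde e_0$. Its symbol is $f_0$.

The element $h=[\tilde e_0,\tilde f_0]$ has symbol $h_0$ and satisfies $[h,\tilde e_0]=2\tilde e_0$. Moreover $\ad\tilde e_0$ kills $[h,\tilde f_0]+2\tilde f_0\in L^{-\alpha_0}$, which is therefore zero. So $(\tilde e_0,h,\tilde f_0)$ is an $\mathfrak{sl}_2$-triple. By \eqref{scalar}, $h-\tilde h_0$ is central, whence $h=\tilde h_0$.

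For $j\geq1$ we have $(\alpha_0,\alpha_j)\leq0$, so $\alpha_0-\alpha_j$ is longer than $\alpha_0$ and is not a weight. Hence $[\tilde e_0,\tilde f_j]=[\tilde e_j,\tilde f_0]=0$. Thus the $\tilde e_i,\tilde f_i,\tilde h_i$ satisfy the Chevalley relations. They also satisfy the Serre relations. Indeed, for $i\neq j$, the element $\tilde e_j$ is a lowest weight vector of weight $a_{ij}$ for the $i$-th triple, and $\ad\tilde e_i$ is nilpotent. The same argument applies to the $\tilde f_j$. Finally, the $\tilde h_i$ satisfy the same linear relation as the $h_i$.

These are defining relations of $S$ \cite[Theorem 9.11]{K2}. We get a homomorphism $S\to L$ which sends each $x\in S_r$ to an element of $F_r$ with symbol $x$. It identifies the completion $\bigoplus_{r<0}S_r\oplus\prod_{r\geq0}S_r\cong\s((t))^\sigma$ with a closed subalgebra of $L$. This subalgebra contains $L^\beta$ for $\beta\neq0$, because $G^\beta\subset S$. By \eqref{generate} it equals $L$.
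\end{proof}

\section{The classification}\label{sec:main}

We can now prove our main result.

\begin{theorem}\label{main}
Let $L$ be a complete filtered Lie algebra of finite growth satisfying Assumptions \ref{ass}. Then $L$ is isomorphic, as a topological Lie algebra, to one of the following:
\begin{enumerate}
\item a finite-dimensional simple Lie algebra;
\item one of the simple linearly compact Lie algebras $W(n)$, $S(n)$, $H(2n)$, $K(2n+1)$;
\item the Witt algebra $\C((t))\partial_t$;
\item a loop algebra $\s((t))^\sigma$.
\end{enumerate}
Conversely, each of these algebras has a complete filtration of finite growth satisfying Assumptions \ref{ass}.
\end{theorem}
\begin{proof}
We may assume that $\dim L=\infty$. Let $F$, $G$, $c$, $d_1$, $\Omega$ be as in Theorem \ref{degeneration}. For $s\geq d_1$ let $H^s$ be the subalgebra of $G$ generated by $G_{\geq-s}$.

Each $H^s$ has finite growth. In non-negative degrees this follows from $\dim F_0/F_n\leq\dim F_0/L_{cn}$. By the Jacobi identity, the negative part of $H^s$ is generated by $G_{-s},\dots,G_{-1}$. So its components of degree $\geq-n$ are spanned by symbols of monomials with at most $n$ entries from $F_{-s}$. If $F_{-s}\subset L_{-b}$, their total dimension is at most $\dim L_{-bn}/L_0$.

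By Theorem \ref{degeneration}(c), all non-zero ideals of $H^s$ meet the finite-dimensional space $\Omega$. Hence each of them contains a minimal ideal. The minimal ideals are non-abelian and unbounded above. Their sum is direct, so there are finitely many of them. The centralizer of this sum in $H^s$ contains no minimal ideal, so it is zero.

If a minimal ideal of some $H^s$ is a loop algebra or the Witt algebra, then we are in case (3) or (4), by Propositions \ref{ideal}, \ref{witt} and \ref{loop}. Suppose that this never happens. By Proposition \ref{minimal}, the elements of $H^s$ of sufficiently negative degree centralize all minimal ideals. So every $H^s$ is bounded below.

Let $H=H^{d_1}$ and let $I$ be a minimal ideal of $H$. The $H$-module $H^s/H$ is finite-dimensional and $I$ is infinite-dimensional, so $I$ acts trivially on it. Thus $[I,H^s]\subset H$. Since $I=[I,I]$, it follows that $[I,H^s]\subset I$. As $s$ is arbitrary, $I$ is a minimal ideal of $G$.

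We apply Proposition \ref{minimal} again, now to $G$ and $I$. We find that, for large $n$, the space $G_{\leq-n}$ centralizes the sum of the minimal ideals of $H$. The centralizer of this sum in $G$ is an ideal of $G$ which meets $H$, and hence $\Omega$, trivially. So it is zero, and $G$ is bounded below. Therefore $L=F_{-n}$ for some $n$, and $L$ is linearly compact. By the theorem of Cartan \cite{C,G1,G2} we are in case (2).

For the converse, in cases (1) and (2) we take the usual filtrations. They have finite depth, so Assumptions \ref{ass}(2) and (3) are obvious. In cases (3) and (4) we take $L_n=t^{n+1}\C[[t]]\partial_t$ and $L_n=L\cap t^n\s[[t]]$, respectively. These filtrations have linear growth, and Assumptions \ref{ass}(1) and (2) are well known. Let $L_n\subset K\subset L_0$. If $y\in N(K)$, then $[y,L_n]\subset L_0$, and a look at the leading term of $y$ bounds the order of its pole. So $N(K)$ is a lattice.
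\end{proof}

\begin{corollary}\label{primitive}
Let $L$ be a simple complete filtered Lie algebra of finite growth. If $L_0$ is an infinite-dimensional maximal subalgebra, of any codimension, then $L$ is one of the algebras of Theorem \ref{main}.
\end{corollary}
\begin{proof}
Any $L_{-d}\neq L_0$ generates $L$. An open ideal $K$ of $L_0$ is non-zero and proper, so $L_0\subset N(K)\neq L$. Hence $N(K)=L_0$, and Assumptions \ref{ass} hold.
\end{proof}

\begin{remark}
The algebras in cases (3) and (4) are the completed, possibly twisted, Lie algebras of formal distributions attached to the Virasoro and current conformal algebras. These are all the finite simple Lie conformal algebras of type $(1,0)$ \cite{DK}. So, in the setting of Theorem \ref{main}, every algebra which is not linearly compact comes from local fields in one variable, although neither fields nor a translation operator were assumed.
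\end{remark}

\begin{remark}
Two questions are left open. First, Assumption \ref{ass}(3) cannot simply be dropped, as is shown by the Weyl algebra modulo scalars with the discrete topology. We do not know whether, in Theorem \ref{main}, it can be replaced by the weaker condition that $L$ is not discrete. Second, Theorem \ref{degeneration} holds for Lie superalgebras, but we have not extended Theorem \ref{main} to them. This would require super analogues of Theorem \ref{mathieu} and of the results of Section \ref{sec:lift}.
\end{remark}

\end{document}
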